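\documentclass[oneside]{amsart}
\usepackage{amsmath,amssymb,amsthm,esint,geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\renewcommand{\S}{\mathbb{S}}
\renewcommand{\H}{\mathbb{H}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\eps}{\varepsilon}

\title[The Willmore energy of Klein bottles]{Dimension reduction for the Willmore energy of Klein bottles: Lawson's bipolar surface is the minimizer}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
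We prove that every immersed Klein bottle in $\S^n$ has Willmore energy at least that of Lawson's bipolar surface $\tilde\tau_{3,1}$, approximately $6.682\pi$. Equality holds only for M\"obius images of this surface. This confirms a conjecture of Hirsch and M\"ader-Baumdicker in every codimension. The proof extends the description of surfaces of revolution by curves in the hyperbolic plane to surfaces without symmetry. We foliate the Klein bottle by circles and measure each circle from its own point of hyperbolic space. Three choices for the resulting curve of points cover all conformal classes.
\end{abstract}

\maketitle

\section{Introduction}

For an immersion $F\colon\Sigma\to\S^n$ of a closed surface with mean curvature vector $H$ and area measure $\mu$, the \emph{Willmore energy} is
\[
\W(F):=\int_\Sigma(1+|H|^2)\dd\mu .
\]
It is invariant under M\"obius transformations, and stereographic projection turns it into $\int|H|^2\dd\mu$ in $\R^n$. Round spheres minimize it with value $4\pi$. Among projective planes the minimum is $6\pi$, attained by the Veronese surface \cite{LY}. Among tori it is $2\pi^2$. This was proved by Marques--Neves \cite{MN} for $n=3$ and very recently by Ni--Wang \cite{NW2} for all $n$. The Klein bottle is the one remaining closed surface with non-negative Euler characteristic.

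\subsection{The Willmore problem for Klein bottles}
Breuning--Hirsch--M\"ader-Baumdicker \cite{BHM} showed that, for $n\geq4$, the infimum of $\W$ among Klein bottles is attained by a smooth embedding. The expected minimizer is Lawson's \emph{bipolar Klein bottle} $\tilde\tau_{3,1}\subset\S^4$, see \cite{Law}. This minimal surface also carries the extremal metric for the first Laplace eigenvalue \cite{JNP,EGJ}. Its energy is
\[
\W_*:=6\pi E\big(\tfrac{2\sqrt2}{3}\big)\approx6.682\pi,
\]
where $E$ is the complete elliptic integral of the second kind. Hirsch and M\"ader-Baumdicker \cite{HM} proved that $\tilde\tau_{3,1}$ is the unique minimizer \emph{in its own conformal class}, and conjectured that it is the unique minimizer among all Klein bottles. Lower bounds were recently studied by Ni--Wang \cite{NW1}. In \cite{NW2} they announce the bound $\W>6\pi$ for all Klein bottles, which answers a question of Kusner.

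Our main result is the sharp bound.

\begin{theorem}\label{thm:main}
Let $n\geq3$ and let $F$ be a smooth immersion of the Klein bottle into $\S^n$. Then $\W(F)\geq\W_*$. Equality holds if and only if $n\ge4$ and, up to reparametrization, $F$ is a M\"obius image of $\tilde\tau_{3,1}\subset\S^4\subseteq\S^n$.
\end{theorem}

This identifies the minimizers of \cite{BHM}. Since $\W$ equals the area on minimal surfaces, we also obtain the following.

\begin{corollary}
The least area of a minimally immersed Klein bottle in a unit sphere of any dimension is $\W_*$.
\end{corollary}

Theorem \ref{thm:main} does not determine the infimum for $n=3$, for which Kusner \cite{Kus} proposed a different Lawson surface; see also \cite{BK}.

\subsection{Dimension reduction without symmetry}
The Willmore energy of a torus of revolution is a multiple of the elastic energy of its profile curve in the hyperbolic plane \cite{BG,LS}. Dall'Acqua--M\"uller--Rupp--Schlierf \cite{DMRS} base their analysis of the conformally constrained Willmore flow on the fact that prescribing the conformal class then amounts to prescribing the length of this curve. We use this reduction for surfaces that have no symmetry.

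Each point of $\H^{n+1}$ determines a round metric on $\S^n$, and the Li--Yau argument \cite{LY} bounds $\W$ from below by the area in one such metric. We foliate the surface by circles and let the point, which we call the \emph{center}, vary from circle to circle. This gives a lower bound that also detects mean curvature (Lemma \ref{lem:center}). Averaging over the circles produces a closed ``profile curve'' in $\H^{n+1}$ whose period is the conformal modulus (Proposition \ref{prop:reduction}).

The conformal classes of Klein bottles are parametrized by one number $\ell>0$, and $\tilde\tau_{3,1}$ corresponds to a value $\ell_0$.
\begin{itemize}
\item For $\ell\geq\ell_0$, the center rests on two M\"obius bands and follows the barycenters of the circles in between.
\item For $\ell\leq0.55\,\ell_0$, we use the transversal foliation. The center is the midpoint between a fixed point and the profile curve.
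\item For $0.55\,\ell_0\leq\ell<\ell_0$, the center runs around a hyperbolic circle.
\end{itemize}
The last range is the delicate one, since the estimate has to become sharp as $\ell\nearrow\ell_0$.

Several ingredients come from earlier work. The balancing arguments go back to Hersch \cite{Her}, and the barycenter is that of Douady--Earle \cite{DE}. Weighting the two coordinate directions differently is an idea of Montiel--Ros \cite{MR}. Ni--Wang \cite{NW2} average over circles in one fixed round metric, and they point out that such averages also give a closed curve for Klein bottles. They control the eccentricity of its first harmonic by a Fourier coefficient of the identity $|F|^2=1$. Lemma \ref{lem:ecc} is an adaptation of that device.

\subsection{Structure of this article}
Section \ref{sec:prelim} describes $\tilde\tau_{3,1}$ and proves the estimate for a moving center. Sections \ref{sec:long}, \ref{sec:short} and \ref{sec:mid} treat the three ranges of $\ell$, and Section \ref{sec:proof} concludes the proof of Theorem \ref{thm:main}. Appendix \ref{app} verifies an elementary scalar inequality.

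\section{Geometric preliminaries}\label{sec:prelim}

\subsection{Flat Klein bottles and the bipolar surface}
By uniformization, every immersed Klein bottle can be parametrized conformally over some $K_\ell$, $\ell>0$. Here $K_\ell$ is the quotient of the Euclidean plane by the group generated by
\[
(x,y)\mapsto(x+2\ell,y),\qquad(x,y)\mapsto(-x,y+\pi).
\]
Both $[0,\ell]\times[0,2\pi]$ and $[0,2\ell]\times[0,\pi]$ are fundamental domains. We write $\fint$ for averages.

Let $\vartheta$ solve $\vartheta'=\sqrt{3+\sin^2\vartheta}$, $\vartheta(0)=0$, and define $\ell_0$ by $\vartheta(\ell_0)=\pi$. Set
\[
\varphi_0:=\sqrt{\tfrac58}\cos\vartheta,\qquad\varphi_1:=\tfrac1{\sqrt2}\sin\vartheta,\qquad\varphi_2:=\tfrac1{\sqrt8}\vartheta',\qquad\lambda_0^2:=\tfrac32+\sin^2\vartheta .
\]
Using $\vartheta''=\sin\vartheta\cos\vartheta$, one checks that $\sum\varphi_l^2=1$, that $\sum(\varphi_l')^2=\sum l^2\varphi_l^2=\lambda_0^2$, and that
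\begin{equation}\label{eq:lame}
-\varphi_l''-2\lambda_0^2\varphi_l=-l^2\varphi_l,\qquad l=0,1,2.
\end{equation}
Thus $(\varphi_0(x),\varphi_1(x)e^{iy},\varphi_2(x)e^{2iy})$ is a conformal minimal immersion $K_{\ell_0}\to\S^4$. This is $\tilde\tau_{3,1}$, see \cite{JNP,EGJ}. In terms of complete elliptic integrals of modulus $\frac12$,
\[
\ell_0=K(\tfrac12)=1.68575\ldots,\qquad\frac{\W_*}{2\pi}=\int_0^{\ell_0}\lambda_0^2\dd x=4E(\tfrac12)-\tfrac32K(\tfrac12)=3.34122\ldots
\]
We will use the constants
\begin{equation}\label{eq:const}
A:=\fint\lambda_0^2\dd x=1.98203\ldots,\qquad k:=\frac{\pi^2}{\ell_0^2}=3.47306\ldots
\end{equation}

\begin{lemma}\label{lem:spec}
Let $e_0\le e_1\le\dots$ be the eigenvalues of $-\partial_x^2-2\lambda_0^2$ on $\R/2\ell_0\Z$, with eigenfunctions $\psi_j$ orthonormal for $\fint\dd x$. Then
\[
e_0=-4,\qquad e_1=-1,\qquad e_2=0,\qquad e_j>8.89\quad\text{for }j\geq3,
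\]
and we may take $\psi_0,\psi_1,\psi_2$ to be positive multiples of $\varphi_2,\varphi_1,\varphi_0$. Moreover, $\fint\psi_1=\fint\psi_2=0$, and $a_0:=\fint\psi_0$ satisfies $a_0^2>0.9948$.
\end{lemma}

\begin{proof}
Since $2\lambda_0^2\leq5$, comparison with $-\partial_x^2$ gives $e_3\geq4k-5>8.89$. So \eqref{eq:lame} yields the three lowest eigenpairs. The means of $\psi_1$ and $\psi_2$ vanish by symmetry. Averaging $(\vartheta'-\sqrt3)(2-\vartheta')\geq0$ gives
\[
\fint(\vartheta')^2\leq(2+\sqrt3)\fint\vartheta'-2\sqrt3\leq\frac{(2+\sqrt3)^2}{8\sqrt3}\Big(\fint\vartheta'\Big)^2,
\]
so $a_0^2\geq8\sqrt3/(2+\sqrt3)^2>0.9948$.
\end{proof}

\subsection{The Willmore energy seen from a moving center}
Let $\ip\cdot\cdot$ be the Minkowski product on $\R^{1,n+1}$, let $\H=\H^{n+1}$ be the future unit hyperboloid, and let $o_*:=(1,0)\in\H$. For timelike $P$ we write $|P|^2:=-\ip PP$. A point $\eta\in\S^n$ corresponds to the null ray through $(1,\eta)$, so Lorentz transformations act on $\S^n$ as M\"obius transformations. We write $\hat F:=(1,F)$.

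For $b\in\R^{n+1}$, let $T_b$ be the boost by the distance $|b|$ in the direction of $b$. If $|b|\to\infty$ and $b/|b|\to\zeta$, then
\begin{equation}\label{eq:conc}
T_b^{-1}\to-\zeta\quad\text{locally uniformly on }\S^n\setminus\{\zeta\}.
\end{equation}

\begin{lemma}\label{lem:center}
Let $F\colon K\to\S^n$ be a conformal immersion of a flat Klein bottle, and let $P\colon K\to\R^{1,n+1}$ be smooth, timelike and future directed. Set $Z:=-\hat F/\ip P{\hat F}$ and $\lambda^2:=\ip{Z_x}{Z_x}=\ip{Z_y}{Z_y}$. Then
\begin{equation}\label{eq:center}
\W(F)\geq\int_K\Big(|P|^2\lambda^2+\ip{P_x}Z^2+\ip{P_y}Z^2+\ip{\Delta P}Z\Big)\dd x\dd y .
\end{equation}
After integrating the last term by parts, this also holds for Lipschitz $P$.
\end{lemma}

\begin{proof}
Any positive multiple $Z$ of $\hat F$ is null and conformal. Hence $\ip{\Delta Z}Z=-2\lambda^2$, and $Z$ and $\Delta Z$ are both orthogonal to $Z_x$ and $Z_y$. It follows that $\ip{\Delta Z}{\Delta Z}/(4\lambda^2)$ changes by $-\Delta\omega$ when $Z$ is replaced by $e^\omega Z$. For $Z=\hat F$ this quantity equals $(1+|H|^2)\lambda^2$. So its integral is $\W(F)$ for every such $Z$.

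Now take $Z$ as in the statement. Then $\ip PZ=-1$ and $\ip P{Z_i}=-\ip{P_i}Z$ for $i=x,y$. The vector $q:=P+\lambda^{-2}\sum_i\ip{P_i}ZZ_i$ satisfies
\[
\ip qZ=-1,\qquad\ip q{\Delta Z}=\ip P{\Delta Z},\qquad\ip qq=-|P|^2-\lambda^{-2}\sum_i\ip{P_i}Z^2 .
\]
The vector $\Delta Z-2\lambda^2q$ is orthogonal to the null vector $Z$, so it has non-negative square. Expanding the square gives
\[
\frac{\ip{\Delta Z}{\Delta Z}}{4\lambda^2}\geq\ip{\Delta Z}P+|P|^2\lambda^2+\sum_i\ip{P_i}Z^2 .
\]
Integration yields \eqref{eq:center}. The last assertion follows by mollifying $P$.
\end{proof}

\subsection{Barycenters of circles}\label{sec:bary}
Consider a compact smooth family of immersed circles in $\S^n$, obtained by restricting $F$ to parallel coordinate lines. For one such circle and $p\in\H$, set
\[
\mathcal B(p):=\fint\log\big(-\ip p{\hat F}\big),\qquad\fint\frac{\hat F}{-\ip p{\hat F}}=:p+c(p).
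\]
Then $c(p)\in T_p\H$ and $\nabla\mathcal B=-c$.

For timelike or null $V$, the Hessian of $\log(-\ip\cdot V)$ is the hyperbolic metric minus the square of the differential. Since the circle is not contained in a pair of points, $\mathcal B$ has positive definite Hessian. By \eqref{eq:conc} and dominated convergence, $c(p)$ approaches the unit vector pointing to $o_*$ as $p\to\infty$, uniformly in the family. In particular, there is $R_*$ such that
\begin{equation}\label{eq:inward}
c(p)\text{ has a positive component towards }o_*\text{ whenever }\dist(p,o_*)\geq R_* .
\end{equation}
So $c$ has a unique zero, the \emph{barycenter}, and it depends smoothly on the circle.

\section{Long Klein bottles}\label{sec:long}

\begin{proposition}\label{prop:long}
Let $F\colon K_\ell\to\S^n$ be a conformal immersion with $\ell\geq\ell_0$. Then $\W(F)\geq\W_*$. If equality holds, then a M\"obius image $f$ of $F$ satisfies $\Delta f+2\lambda_0^2f=0$ for $0<x<\ell_0/2$.
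\end{proposition}

\begin{proof}
Let $x_1:=\ell_0/2$, and let $p(x)$ be the barycenter of the circle $F(x,\cdot)$. Define
\[
P(x):=\begin{cases}p(x_1)&\text{for }0\leq x\leq x_1,\\p(x)&\text{for }x_1\leq x\leq\ell-x_1,\\p(\ell-x_1)&\text{for }\ell-x_1\leq x\leq\ell,\end{cases}
\]
and extend $P$ evenly and $2\ell$-periodically. This is a Lipschitz map on $K_\ell$, so Lemma \ref{lem:center} gives
\[
\W(F)\geq\int_0^\ell\int_0^{2\pi}\big(\ip{Z_x}{Z_x}+\ip{P'}Z^2-\ip{P'}{Z_x}\big)\dd y\dd x .
\]

On the middle interval, $Z=p+D$ with $D\perp p$ and $\fint D\dd y=0$. Since $\ip{D_x}p=-\ip D{p'}$, the average of the integrand over $y$ is
\[
\fint\big(\ip{D_x}{D_x}+\ip{p'}D^2\big)\dd y=\fint|D_x^\perp|^2\dd y\geq0,
\]
where $\perp$ denotes the projection onto $p^\perp$.

For the first interval, apply a M\"obius transformation such that $p(x_1)=o_*$. Then $Z=(1,f)$ and the integrand is $\frac12|\nabla f|^2$. Write $f=\sum_lf_l(x)e^{ily}$. The choice of the barycenter gives $f_0(x_1)=0$. The identity $f(0,y+\pi)=f(0,y)$ gives $f_l(0)=0$ for odd $l$.

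The functions $\varphi_0,\varphi_1,\varphi_2$ are positive on $(0,x_1)$. They satisfy Neumann--Dirichlet, Dirichlet--Neumann and Neumann--Neumann boundary conditions, respectively. By \eqref{eq:lame}, they are the first eigenfunctions of $-\partial_x^2-2\lambda_0^2$ for these conditions. Using $\varphi_0$ for $l=0$, $\varphi_1$ for odd $l$, and $\varphi_2$ for even $l\neq0$, we find
\[
\int_0^{x_1}\big(|f_l'|^2+(l^2-2\lambda_0^2)|f_l|^2\big)\dd x\geq0\quad\text{for all }l\in\Z .
\]
Since $|f|=1$, summing over $l$ shows that the first interval contributes at least $2\pi\int_0^{x_1}\lambda_0^2\dd x=\W_*/2$. The same argument applies to the last interval, and so $\W(F)\ge\W_*$.

In case of equality, $f_l$ is a constant vector times $\varphi_{|l|}$ for $|l|\leq2$, and $f_l=0$ otherwise. The equation for $f$ then follows from \eqref{eq:lame}.
\end{proof}

\section{Dimension reduction for short Klein bottles}\label{sec:short}

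In this section we rescale $K_\ell$ so that $x$ has period $2\pi$. The glide reflection becomes $(x,y)\mapsto(-x,y+L)$ with $L:=\pi^2/\ell$. Averages over the circles $F(\cdot,y)$ are therefore $L$-periodic in $y$.

\subsection{The profile curve}
Let $P=P(y)$ be smooth, $L$-periodic, timelike and future directed. The average $G:=\fint Z\dd x$ is timelike, because the circles are not constant. We define the \emph{profile curve} $\gamma:=G/|G|\colon\R/L\Z\to\H$. It depends only on the direction of $P$. Set
\[
v:=|\gamma'|,\qquad m:=\max\{1,v^2\},\qquad\phi:=-\ip P\gamma .
\]

\begin{proposition}\label{prop:reduction}
We have
\begin{equation}\label{eq:reduction}
\W(F)\geq2\pi\int_0^L\Big(\frac{m|P|^2+\ip{P'}\gamma^2}{\phi^2}+\frac{\ip{P''}\gamma}{\phi}\Big)\dd y .
\end{equation}
\end{proposition}

\begin{proof}
Since $\ip PG=-1$, we have $G=\rho\gamma$ with $\rho:=1/\phi$. The field $D:=Z-G$ lies in the Euclidean space $P^\perp$, has mean zero, and satisfies $\fint|D|^2\dd x=\rho^2$. Wirtinger's inequality gives
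\[
\fint\lambda^2\dd x=\fint|D_x|^2\dd x\geq\rho^2 .
\]
On the other hand, $\ip{G'}{G'}=\rho^2v^2-(\rho')^2$ and $|P|^2\ip{D_y}{D_y}+\ip{P'}D^2=|P|^2|D_y^\perp|^2$. Differentiating $\fint|D|^2\dd x=\rho^2$ shows that $\fint|D_y^\perp|^2\dd x\geq(\rho')^2$. Hence, using $\lambda^2=\ip{Z_y}{Z_y}$,
\[
\fint\big(|P|^2\lambda^2+\ip{P'}Z^2\big)\dd x\geq|P|^2\rho^2v^2+\ip{P'}G^2 .
\]
By the first estimate and Jensen's inequality, the same holds with $v^2$ replaced by $1$. Now apply Lemma \ref{lem:center}.
\end{proof}

\begin{remark}
The same proof applies to tori. Consider a torus of revolution with $P$ in the hyperbolic plane of its profile. Then $\gamma$ is the usual profile curve, $v=1$, and $L$ is its length. If its curvature satisfies $|\vec\kappa|<2$, the choice $P=2\gamma+\vec\kappa$ turns the right hand side of \eqref{eq:reduction} into $\frac\pi2\int|\vec\kappa|^2\dd s$. This is the formula used in \cite{DMRS}.
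\end{remark}

\subsection{The midpoint as center}
Fix $o\in\H$. For each $y$, let $p(y)$ minimize $\mathcal B+\log(-\ip\cdot o)$, where $\mathcal B$ belongs to the circle $F(\cdot,y)$. By Section \ref{sec:bary}, the minimizer is unique and smooth in $(o,y)$.

The minimality condition says that $o$ is a positive multiple of $p-c(p)$, while $\gamma$ is a positive multiple of $p+c(p)$. So $p$ is the midpoint of $o$ and $\gamma$, and we may use $P:=\gamma+o$ in \eqref{eq:reduction}. For this choice,
\[
|P|^2=2\phi,\qquad\ip{P'}\gamma=0,\qquad\ip{P''}\gamma=-v^2,\qquad\phi=1+\cosh\dist(o,\gamma).
\]
Let $\xi(y)\in T_o\H$ be the position of $\gamma(y)$ in the Poincar\'e ball centered at $o$, and set $u:=|\xi|^2$. Then $1/\phi=(1-u)/2$ and $|\xi'|=v/\phi$. Since $2m-v^2\geq m$, we obtain
\begin{equation}\label{eq:S}
\frac{\W(F)}{2\pi}\geq S:=\int_0^L\frac m\phi\dd y .
\end{equation}

\begin{lemma}\label{lem:balance}
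Let $\chi(o,y)$ be continuous and positive. Then there exists $o\in\H$ with $\int_0^L\chi\,\xi\dd y=0$.
\end{lemma}

\begin{proof}
Suppose that $\dist(o,o_*)>R_*$. We claim that $\dist(p,o_*)<\dist(o,o_*)$ for every $y$. This is clear if $\dist(p,o_*)<R_*$. Otherwise, the direction from $p$ to $o$ is that of $-c(p)\neq0$. By \eqref{eq:inward}, the distance to $o_*$ increases initially along this geodesic. By convexity it keeps increasing, which proves the claim.

Since $\xi$ points from $o$ to $p$, the continuous vector field $o\mapsto\int\chi\xi\dd y$ points inwards on large spheres about $o_*$. It therefore has a zero.
\end{proof}

\begin{proposition}\label{prop:short}
If $F\colon K_\ell\to\S^n$ is a conformal immersion with $\ell\leq0.55\,\ell_0$, then $\W(F)>\W_*$.
\end{proposition}

\begin{proof}
We have $\omega:=2\pi/L=2\ell/\pi<0.591$. Suppose that $\W(F)\leq\W_*$. Then $S<3.342$ for every choice of $o$.

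\textbf{Case 1: $\omega\leq\frac12$.} Apply Lemma \ref{lem:balance} with $\chi=m/\phi$, and reparametrize $\xi$ by $\dd\sigma=(m/\phi)\dd y$. Since $v\leq m$, we obtain a $1$-Lipschitz curve on $\R/S\Z$ with mean zero. Let $\bar u:=\fint u\dd\sigma$. Wirtinger's inequality gives $\bar u\leq S^2/(4\pi^2)<0.283$. For every $\sigma_0$,
\[
u(\sigma_0)+\bar u=\fint|\xi(\sigma_0)-\xi(\sigma)|^2\dd\sigma\leq\frac{S^2}{12}<0.931 .
\]
Therefore
\[
L\leq2S\fint\Big(1+\frac u{1-u}\Big)\dd\sigma\leq2S\Big(1+\frac{\bar u}{0.069+\bar u}\Big)<12.1<4\pi,
\]
which contradicts $\omega\leq\frac12$.

\textbf{Case 2: $\frac12<\omega<0.591$.} By Lemma \ref{lem:balance}, we may choose $o$ such that $\eta:=\frac1{10}(9+u)\xi$ has mean zero with respect to $\dd y$. We have
\[
1-|\eta|^2=\frac{(1-u)(100+19u+u^2)}{100},\qquad|\eta'|\leq\frac{9+3u}{10}\cdot\frac v\phi .
\]
By Wirtinger's inequality,
\begin{align*}
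2\pi=\omega L&\leq\int_0^L\Big(\omega(1-|\eta|^2)+\frac{|\eta'|^2}\omega\Big)\dd y\\
&\leq2\int_0^L\frac m\phi\Big(\omega\,\frac{100+19u+u^2}{100}+\frac{81-27u-45u^2-9u^3}{400\,\omega}\Big)\dd y .
\end{align*}
Since $\omega^2<0.35$, all non-constant powers of $u$ in the last bracket have negative coefficients. So the bracket is at most $\omega+0.2025/\omega<0.934$. This gives $S>\pi/0.934>3.36$, a contradiction.
\end{proof}

\section{The intermediate range}\label{sec:mid}

This section is devoted to the following result.

\begin{proposition}\label{prop:mid}
If $F\colon K_\ell\to\S^n$ is a conformal immersion with $0.55\,\ell_0\leq\ell<\ell_0$, then $\W(F)>\W_*$.
\end{proposition}

Write $\nu:=\ell/\ell_0=1-\eps$, so that $0<\eps\leq0.45$. We rescale $x$ to have period $2\ell_0$ and denote the unchanged second coordinate by $z$. The glide reflection is $(x,z)\mapsto(-x,z+\pi)$. The conformal structure is that of $\dd x^2+\nu^{-2}\dd z^2$, and the area of this metric is $2\pi\ell_0/\nu$. Unless a variable is indicated, $\fint$ is the average over the Klein bottle.

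\subsection{A rotating center}
For $b\in\R^{n+1}$ and a matrix $B=(B_1,B_2)\in\R^{(n+1)\times2}$, set
\[
\Theta(z):=T_b\,T_{B_1\cos2z+B_2\sin2z},\qquad f(x,z):=\Theta(z)^{-1}F(x,z)\in\S^n .
\]
Since $\Theta$ is $\pi$-periodic, $f$ is defined on the Klein bottle. Let
\[
N:=\fint f\psi_0,\qquad M:=2\Big(\fint f\psi_0\cos2z,\ \fint f\psi_0\sin2z\Big)\in\R^{(n+1)\times2},
\]
and let $\sigma_1\geq\sigma_2\geq0$ be the singular values of $M$. Define $t_0>0$ by $\cosh t_0=1+0.3\eps^2$.

\begin{lemma}\label{lem:align}
There exist $b\in\R^{n+1}$, $t\in[0,t_0]$ and a matrix $U=(U_1,U_2)$ with orthonormal columns such that, for $B=tU$,
\begin{enumerate}
\item[(i)] $N=0$;
\item[(ii)] $M=U\sqrt{M^TM}$;
\item[(iii)] $t=t_0$ or $\sigma_2=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\mathcal C$ be the compact convex set of matrices $B$ with operator norm at most $t_0$. For $|b'|\leq t_0$ and $\eta\in\S^n$, the product $T_{b'}^{-1}\eta\cdot\eta$ is a positive multiple of
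\[
1+(\cosh|b'|-1)\cos^2\theta-\sinh|b'|\cos\theta,
\]
where $\theta$ is the angle between $b'$ and $\eta$. It is positive because $\sinh t_0<1$. By \eqref{eq:conc}, dominated convergence and $\psi_0>0$, there is thus a radius $r$ such that $N\cdot b<0$ for $|b|=r$ and all $B\in\mathcal C$.

For $i\in\mathbb N$ define $\Phi_i(M):=\min\{t_0,i\sigma_2\}M(M^TM)^{-1/2}$ if $\sigma_2>0$, and $\Phi_i(M):=0$ otherwise. This map is continuous with values in $\mathcal C$. Let $\Pi$ be the nearest point projection onto $\{|b|\leq r\}$. By Brouwer's theorem, the map $(b,B)\mapsto(\Pi(b+N),\Phi_i(M))$ has a fixed point.

At this point $|b|<r$, and hence $N=0$. Moreover, $B=tU$ with $U$ as in (ii), and $t=t_0$ or $\sigma_2\leq t_0/i$. The claim follows by passing to a convergent subsequence as $i\to\infty$.
\end{proof}

Fix these data and set
\[
\delta:=\cosh t-1\in[0,0.3\eps^2],\qquad s:=\sinh t,\qquad w:=s(1+\delta),\qquad e(z):=U_1\cos2z+U_2\sin2z .
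\]
Let $J$ be the linear map with $JU_1=U_2$ and $JU_2=-U_1$ that vanishes on the orthogonal complement of $U_1,U_2$. Finally, let
\[
X:=\fint|f_x|^2,\qquad Y:=\fint|f_z+2\delta Jf|^2,\qquad\bar g:=\fint f\cdot e .
\]

\begin{lemma}\label{lem:XY}
If $\W(F)\leq\W_*$, then
\begin{equation}\label{eq:XY}
X\leq A\nu+4\nu^2(s^2+w\bar g),\qquad Y\leq\frac A\nu-4w\bar g .
\end{equation}
\end{lemma}

\begin{proof}
We apply Lemma \ref{lem:center} with $P:=\Theta o_*$, so that $Z=\Theta(1,f)$. Let $a:=2sJe$. From $T_{te(z)}=e^{2zJ}T_{tU_1}e^{-2zJ}$ we compute
\[
\Theta^{-1}\Theta'(V_0,V)=(a\cdot V,\ V_0a+2\delta JV),\qquad a'+2\delta Ja=-4we .
\]
Hence $\ip{P'}Z=a\cdot f$ and $\ip{P''}Z=-4s^2-4w\,f\cdot e$. Conformality reads
\[
\lambda^2=|f_x|^2=\nu^2\big(|f_z+2\delta Jf+a|^2-(a\cdot f)^2\big).
\]
Since $\W_*=2\pi\ell_0A$, inequality \eqref{eq:center} gives
\[
A\nu\geq\fint\big(\lambda^2+\nu^2(a\cdot f)^2\big)-4\nu^2(s^2+w\bar g).
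\]
The first expression for $\lambda^2$ yields the bound on $X$. The second yields the bound on $Y$, because integration by parts shows that $\fint|f_z+2\delta Jf+a|^2=Y+8w\bar g+4s^2$.
\end{proof}

\subsection{Spectral estimates}
Expand $f=\sum_{j\geq0,\,l\in\Z}f_{j,l}\,\psi_j(x)e^{ilz}$ and write $\mu_{j,l}:=|f_{j,l}|^2$, so that $\sum\mu_{j,l}=1$. The functions $\psi_0,\psi_2$ are even and $\psi_1$ is odd. By the glide symmetry, only even $l$ occur for $j=0,2$, and only odd $l$ occur for $j=1$. Also $f_{0,0}=N=0$. By Lemma \ref{lem:spec}, all terms of
\[
\D:=\sum_{j,l}(e_j+l^2)\mu_{j,l}
\]
are therefore non-negative. The coefficient vanishes exactly for the modes $(0,\pm2)$, $(1,\pm1)$ and $(2,0)$, which are the modes of $\tilde\tau_{3,1}$. Set
\[
g:=\frac{\sigma_1+\sigma_2}2,\qquad h:=\frac{\sigma_1-\sigma_2}2,\qquad C:=g^2+h^2=\mu_{0,2}+\mu_{0,-2},
\]
\[
d:=\sum_{|l|\geq4}\mu_{0,l}+\sum_{j\geq3,\,l}\mu_{j,l}.
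\]
Write $h^2=\varrho g^2$ with $\varrho\in[0,1]$, where $\varrho:=1$ if $g=0$. Lemma \ref{lem:align}(iii) then says that
\begin{equation}\label{eq:alt}
\delta=0.3\eps^2\quad\text{or}\quad\varrho=1 .
\end{equation}

\begin{lemma}\label{lem:modes}
With $\kappa:=(1-2\delta)^2$, $\alpha:=12\delta(2-\delta)$ and $\alpha':=4\delta(2-3\delta)$, we have
\begin{align}
Y+\kappa X&\geq2A\kappa+\kappa\D+\alpha g^2+\alpha'h^2,\label{eq:m1}\\
X&\geq k(1-C-d),\label{eq:m2}\\
|\bar g-g|&\leq0.01+d/5.\label{eq:m3}
\end{align}
\end{lemma}

\begin{proof}
Since $|f|=1$, we have $X=2A+\sum e_j\mu_{j,l}$. Identify the span of $U_1,U_2$ with $\mathbb C$. A mode of frequency $l$ of the complex component of $f$ enters $Y$ with weight $(l+2\delta)^2$. A mode of the orthogonal component enters with weight $l^2$. Both weights are at least $\kappa l^2$.

By Lemma \ref{lem:align}(ii), the modes $(0,\pm2)$ of $f$ lie in the complex component. There the coefficient of $\psi_0e^{2iz}$ is $g$, and that of $\psi_0e^{-2iz}$ has modulus $h$. So they contribute $4(1+\delta)^2g^2+4(1-\delta)^2h^2$ to $Y$. Since $\alpha=4(1+\delta)^2-4\kappa$ and $\alpha'=4(1-\delta)^2-4\kappa$, this proves \eqref{eq:m1}.

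The constant function $1$ is orthogonal to $\psi_1$ and $\psi_2$. By Cauchy--Schwarz, $\fint|\fint f\dd x|^2\dd z\leq C+d$, and \eqref{eq:m2} follows from Wirtinger's inequality in $x$.

Finally, $g=\fint\psi_0f\cdot e$, and $1-a_0\psi_0$ lies in the closed span of $\{\psi_j\}_{j\geq3}$ and has norm $\sqrt{1-a_0^2}$. Since $g\leq1$,
\[
|\bar g-g|\leq1-a_0+\sqrt{(1-a_0^2)d}\leq0.003+0.073\sqrt d\leq0.01+d/5 .\qedhere
\]
\end{proof}

The next lemma shows that an eccentric first harmonic forces $\D$ to be large.

\begin{lemma}\label{lem:ecc}
We have $\D\geq7.6\,d+\varrho\,(6g^2+1.18\,C-1.56)$.
\end{lemma}

\begin{proof}
The coefficient of $e^{4iz}$ in $\fint|f|^2\dd x=1$ vanishes, that is, $\sum_{j,l}f_{j,l+4}\cdot\overline{f_{j,l}}=0$. The term with $(j,l)=(0,-2)$ has modulus $(\sigma_1^2-\sigma_2^2)/4=gh$. Multiplying by $6\sqrt\varrho$, we get
\[
6\varrho g^2\leq\sum_{(j,l)\neq(0,-2)}6\sqrt\varrho\,|f_{j,l}||f_{j,l+4}| .
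\]
A term with $l=-2$ is at most $3(\mu_{j,2}+\mu_{j,-2})$. Terms containing $f_{0,0}$ vanish. In each remaining term the two frequencies have different moduli $i'<i$. We bound it by Young's inequality,
\[
6\sqrt\varrho\,|f_{j,i'}||f_{j,i}|\leq\tau_i\mu_{j,i}+\frac{9\varrho}{\tau_i}\mu_{j,i'},\qquad\tau_i:=\begin{cases}i^2-12&\text{if }j=0,\\i^2-1.3&\text{if }j\geq1.\end{cases}
\]
After summation, the coefficient of $\mu_{j,l}$ is bounded as follows.
\[
\begin{array}{c|cccc}
&l=0&|l|=1&|l|=2&|l|\geq3\\\hline
j=0&&&0.375\varrho&l^2-11.8\\
j\geq1&1.23\varrho&1.55\varrho&3.3&l^2-1
\end{array}
\]
Apart from the modes $(0,\pm2)$, $(1,\pm1)$ and $(2,0)$, these bounds do not exceed $e_j+l^2$. For the modes contained in $d$, they are smaller than $e_j+l^2$ by at least $7.6$. The modes $(1,\pm1)$ and $(2,0)$ have total mass at most $1-C$. Hence
\[
6\varrho g^2\leq\D-7.6\,d+\varrho\big(0.375\,C+1.55(1-C)\big),
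\]
and the claim follows since $C\le1$.
\end{proof}

\subsection{Reduction to a scalar inequality}
Define
\begin{align*}
\beta&:=4w(1-\kappa\nu^2),&R&:=\frac{A\eps^2}\nu+(1-\kappa)A(1+\eps)+4\kappa\nu^2s^2+0.01\beta,\\
c_1&:=1.152\,\nu^2w,&c_0&:=0.4292+0.5708\,\eps-1.152\,\nu^2(s^2+0.01w).
\end{align*}
These are explicit functions of $\eps$ and $\delta$, because $s^2=\delta(2+\delta)$. For $0<\eps\leq0.45$ and $0\leq\delta\leq0.3\eps^2$ they satisfy
\begin{equation}\label{eq:basic}
s^2\leq0.619\,\eps^2,\quad w\leq0.835\,\eps,\quad\kappa\geq0.77,\quad1-\kappa\leq2s^2,\quad\beta\leq1.51,\quad c_1\leq0.144,
\end{equation}
and $0.42<c_0<0.69$. Finally, set
\[
\Psi(g,\varrho):=(\alpha+\alpha'\varrho)g^2+\beta g+\kappa\varrho\big((7.18+1.18\varrho)g^2-1.56\big)+5\big(c_0-c_1g-(1+\varrho)g^2\big)_+ .
\]

\begin{lemma}\label{lem:scalar}
Let $0<\eps\leq0.45$, $0\leq\delta\leq0.3\eps^2$, $g\geq0$ and $\varrho\in[0,1]$. If \eqref{eq:alt} holds, then $\Psi(g,\varrho)>R$.
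\end{lemma}

The proof is elementary and is given in Appendix \ref{app}.

\begin{proof}[Proof of Proposition \ref{prop:mid}]
Suppose that $\W(F)\leq\W_*$. Inserting \eqref{eq:XY} into \eqref{eq:m1} gives
\[
\kappa\D+\alpha g^2+\alpha'h^2+\beta\bar g\leq\frac A\nu-\kappa A(2-\nu)+4\kappa\nu^2s^2=R-0.01\beta .
\]
By \eqref{eq:m3} and Lemma \ref{lem:ecc}, it follows that
\begin{equation}\label{eq:almost}
(\alpha+\alpha'\varrho)g^2+\beta g+\kappa\varrho\big((7.18+1.18\varrho)g^2-1.56\big)+\Big(7.6\kappa-\frac\beta5\Big)d\leq R .
\end{equation}
Next, \eqref{eq:const} gives $A/k\leq0.5708$ and $4/k\leq1.152$. So \eqref{eq:XY}, \eqref{eq:m2} and \eqref{eq:m3} imply
\[
\Big(1+\frac{c_1}5\Big)d\geq c_0-c_1g-(1+\varrho)g^2 .
\]
By \eqref{eq:basic}, we have $7.6\kappa-\beta/5>5.5>5(1+c_1/5)$. Thus \eqref{eq:almost} yields $\Psi(g,\varrho)\leq R$, which contradicts Lemma \ref{lem:scalar}.
\end{proof}

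\section{Proof of the main result}\label{sec:proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Parametrize $F$ conformally over $K_\ell$. Propositions \ref{prop:long}, \ref{prop:short} and \ref{prop:mid} give $\W(F)\geq\W_*$, with strict inequality if $\ell<\ell_0$.

Suppose that $\W(F)=\W_*$. Then $F$ minimizes $\W$ among all immersed Klein bottles, so it is a Willmore immersion. By analytic regularity for elliptic systems \cite{Mor}, it is real analytic in conformal coordinates. Hence the equation $\Delta f+2\lambda_0^2f=0$ from Proposition \ref{prop:long} holds in the whole plane. This means that $f$ is minimal with $|f_x|^2=\lambda_0^2$, so
\[
\W_*=\W(f)=2\pi\int_0^\ell\lambda_0^2\dd x .
\]
This forces $\ell=\ell_0$. By \cite{HM}, the only minimizers of $\W$ in the conformal class of $\tilde\tau_{3,1}$, in any codimension, are its M\"obius images. These are not contained in a three-sphere, so $n\geq4$. Conversely, every such image has energy $\W_*$.
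\end{proof}

\appendix
\section{Technical proofs}\label{app}

\begin{proof}[Proof of Lemma \ref{lem:scalar}]
Let $g_\varrho$ be the positive root of $(1+\varrho)g^2+c_1g=c_0$. We will use that
\[
\Lambda:=\tfrac12(\alpha+\alpha')+4.18\kappa=4.18-0.72\delta+4.72\delta^2\in[4.15,4.18].
\]

\textbf{Step 1: Reduction to three points.}
The function $\Psi(\cdot,\varrho)$ is increasing for $g\geq g_\varrho$. On $[0,g_\varrho]$ it is a quadratic polynomial. Its leading coefficient is convex in $\varrho$, and equals $\alpha-5<0$ at $\varrho=0$ and $2\Lambda-10<0$ at $\varrho=1$. So the polynomial is concave, and
\[
\Psi(g,\varrho)\geq\min\{\Psi(0,\varrho),\Psi(g_\varrho,\varrho)\}\geq\min\{\Psi(0,1),\Psi(g_\varrho,\varrho)\}.
\]
For $g=g_\varrho\in[g_1,g_0]$ we can write
\[
\Psi(g_\varrho,\varrho)=\alpha g^2+\beta g+(c_0-c_1g-g^2)\Big(\alpha'+6\kappa-\kappa\,\frac{1.56-1.18c_0+1.18c_1g}{g^2}\Big).
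\]
The last bracket is increasing in $g$. Replacing it by its value $\Gamma$ at $g_1$ gives a quadratic lower bound which is exact at $g_1$ and $g_0$. If $\Gamma\geq\alpha$, this quadratic is concave. If $\Gamma<\alpha$, it is increasing, since $\alpha c_1\leq8.3\,\eps^2\nu^2w\leq4\eps w\leq\beta$. In both cases its minimum is attained at an endpoint.

It therefore suffices to show that $\Psi(0,1)>R$ and $\Psi(g_1,1)>R$ for all admissible $\delta$, and that $\Psi(g_0,0)>R$ for $\delta=0.3\eps^2$.

\textbf{Step 2: The point $(0,1)$.}
Using $1-\kappa\leq2s^2$ and $\kappa\le1$, we find
\[
\Psi(0,1)-R\geq0.586+2.854\eps-\frac{A\eps^2}\nu-s^2(0.85+3.97\eps+9.76\nu^2)-0.1w .
\]
The function $\eps(0.85+3.97\eps+9.76\nu^2)$ is increasing and at most $2.52$. By \eqref{eq:basic}, the three negative terms add up to at most $(1.63+1.57+0.09)\eps$. So the right hand side is positive.

\textbf{Step 3: The point $(g_1,1)$.}
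Since $2g_1^2=c_0-c_1g_1$, we have
\[
\Psi(g_1,1)=2\Lambda g_1^2+\beta g_1-1.56\kappa\geq4.15c_0+(\beta-4.15c_1)g_1-1.56\kappa .
\]
Set $Q:=0.85+3.97\eps+8.79\nu^2=9.64-13.61\eps+8.79\eps^2$. By \eqref{eq:basic},
\begin{equation}\label{eq:step3}
\Psi(g_1,1)-R\geq0.22+2.36\eps-\frac{A\eps^2}\nu-Qs^2+4wg_1(1-2.25\nu^2)-0.06w .
\end{equation}

First let $\eps\leq\frac13$. Then $1-2.25\nu^2\leq0$, and
\[
g_1\leq\sqrt{c_0/2}\leq0.56,\quad s^2\leq0.61\eps^2,\quad w\leq0.81\eps,\quad A/\nu\leq2.98,\quad Q\leq9.64-10.6\eps .
\]
Inserting these bounds, the right hand side of \eqref{eq:step3} is at least $0.22+0.04\eps-0.7\eps^2+2.3\eps^3>0$.

Now let $\frac13\leq\eps\leq0.45$. Then $1-2.25\nu^2\geq0$. Also $c_0\geq0.55$, and so $g_1\geq0.48$. Write $s=\theta\eps$ with $0\leq\theta\leq0.787$. The right hand side of \eqref{eq:step3} is at least
\[
0.197+2.36\eps-\frac{A\eps^2}\nu-\theta^2\eps^2Q+1.92\,\theta\eps(1-2.25\nu^2).
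\]
This is concave in $\theta$. It is also concave in $\eps$: the function $\eps^2Q$ is convex, the third term has second derivative at most $-13$, and the last term has second derivative at most $7$. The values at the four corners are bounded below as follows.
\[
\begin{array}{c|cc}
&\theta=0&\theta=0.787\\\hline
\eps=1/3&0.65&0.23\\
\eps=0.45&0.52&0.08
\end{array}
\]
Hence $\Psi(g_1,1)>R$.

\textbf{Step 4: The point $(g_0,0)$ for $\delta=0.3\eps^2$.}
In this case
\[
\alpha=\eps^2(7.2-1.08\eps^2),\qquad1-\kappa=1.2\eps^2(1-0.3\eps^2),\qquad s^2=0.6\eps^2(1+0.15\eps^2).
\]
We bound $R$, $\beta$ and $g_0$ in turn.

Using $\kappa(1+0.15\eps^2)\leq1-\eps^2$ and $A/\nu\leq1.983(1+\eps+\eps^2)+3.61\eps^3$, we get
\begin{equation}\label{eq:Rb}
\frac{R-0.01\beta}{\eps^2}\leq6.763-0.437\eps+1.27\eps^2+7.7\eps^3-2.4\eps^4\leq6.77+3.5\eps^2 .
\end{equation}
The last step holds because $7.7\eps^2-2.4\eps^3-2.23\eps$ is convex on $[0,0.45]$ and less than $0.437$ at both endpoints.

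Next, $4w\geq3.098\,\eps(1+0.3\eps^2)$ and $1-\kappa\nu^2\geq\eps(2-\eps)+1.12\eps^2\nu^2$. Since $0.12-0.55\eps+0.85\eps^2>0$,
\begin{equation}\label{eq:betab}
\frac\beta{\eps^2}\geq3.098\,(2+0.12\eps-1.64\eps^2+0.85\eps^3)\geq3.098\,(2-1.09\eps^2)\geq6.19-3.4\eps^2 .
\end{equation}

Finally, let $\tilde g:=0.65+0.4\eps^2$. From $w\leq0.775\,\eps(1+0.38\eps^2)$ we obtain $w(\tilde g+0.01)\leq\eps(0.512+0.53\eps^2)$, and therefore
\begin{align*}
c_0-c_1\tilde g-\tilde g^2&\geq0.4292+0.5708\eps-\eps\nu^2(0.59+0.715\eps+0.611\eps^2)-\tilde g^2\\
&=0.0067-0.0192\eps-0.055\eps^2+0.229\eps^3+\eps^4(0.347-0.611\eps).
\end{align*}
The last term is non-negative. The cubic attains its minimum on $[0,0.45]$ near $\eps=0.265$, where it exceeds $0.001$. Hence $g_0\geq\tilde g$.

Together with \eqref{eq:betab}, this gives
\[
\frac{\Psi(g_0,0)-0.01\beta}{\eps^2}\geq(7.2-1.08\eps^2)\tilde g^2+(6.19-3.4\eps^2)(\tilde g-0.01)\geq7+3.4\eps^2 .
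\]
This exceeds the bound in \eqref{eq:Rb}, so $\Psi(g_0,0)>R$.
\end{proof}

\end{document}
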